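\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Eyring--Kramers Law Uniformly in the Volume]{Metastability of Two-dimensional Ising and Potts Models Without External Fields: The Eyring--Kramers Law Uniformly in the Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero-field Ising and Potts models on the $K\times L$ torus under the Metropolis--Hastings dynamics and under a non-reversible cyclic dynamics. We prove the Eyring--Kramers law and the Markov chain model reduction as $\beta\to\infty$ and $K\to\infty$, with no relation between the two rates. The mean transition time is explicit in terms of the surface tension $\st$ and two Bessel functions. On square tori, a sharp formula was known for $L^{3}\ll e^{\beta}$, and Kim and Seo conjectured that it persists for $L^{1/4}\ll e^{\beta}$. We show that, within this range, it holds exactly when $L\ll e^{\beta}$, so the conjecture is false. At a fixed low temperature, our result shows that the Metropolis--Hastings relaxation time has order $L^{2}e^{2\st L}$, and it identifies the constant up to a factor that tends to one as $\beta\to\infty$.
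\end{abstract}
\maketitle

\section{Introduction}

The $q$-state Potts model without an external field has $q$ symmetric phases at low temperature, and a local dynamics passes between them only rarely. The Eyring--Kramers (EK) law is the asymptotic formula for the mean time of this passage, including its prefactor. We are concerned with the $K\times L$ torus, $K\le L$, at inverse temperature $\beta$.

\subsection{Transition time of Ising and Potts models}

\subsubsection*{Fixed lattices}
For the Metropolis--Hastings (MH) dynamics, Nardi and Zocca \cite{NZ} found the energy barrier $\Gamma=2K+2$, and Bet, Gallo and Nardi \cite{BGN} described the gates. Kim and Seo \cite[Theorem 3.2]{KS1} proved that the mean time from one ground state to another is $(\kappa+o(1))e^{\Gamma\beta}$ as $\beta\to\infty$. Their constant $\kappa=\kappa(K,L)$ equals $\nu_0/4+o(1)$ as $K\to\infty$, where
\[
\nu_0=1\ \text{ if }K<L,\qquad \nu_0=1/2\ \text{ if }K=L.
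\]
They obtained the same law, with $\Gamma=2K+4$, for a non-reversible cyclic dynamics.

\subsubsection*{Growing lattices}
For the MH dynamics with $K=L\to\infty$, Kim and Seo \cite{KS2} proved the formula $(\frac18+o(1))e^{\Gamma\beta}$ under the condition $L^{3}\ll e^{\beta}$. In the remark following that theorem, they conjectured that $L^{1/4}\ll e^{\beta}$ suffices. We know of no sharp result beyond $L^3\ll e^\beta$, and of none for the cyclic dynamics in growing volumes.

\subsubsection*{Fixed temperature}
For the Ising model in a box with free boundary, the exponential rate of the relaxation time is the surface tension \cite{Ma,CGMS}. These results do not reach the prefactor. On the torus, Brendel, Barkema and van Beijeren \cite{BBB} gave a non-rigorous theory, supported by simulations, in which two interfaces are nucleated, diffuse around the torus and annihilate. The recent polynomial mixing theorem of Ganguly and Gheissari \cite{GG} concerns plus boundary conditions, where there is no such transition.

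\subsubsection*{Our result}
We remove every relation between $\beta$ and $K$. With $\lambda=Ke^{-\beta}$, the mean transition time of the MH dynamics between two given phases is asymptotic to
\begin{equation}\label{e_T}
T:=\frac{\nu_0}{4}\,e^{2\beta+2\st K}\,\frac{\lambda\,e^{4\lambda}}{I_0(2\lambda)\,I_1(2\lambda)},
\end{equation}
where $\st$ is the surface tension and $I_j$ is the modified Bessel function. For the cyclic dynamics, it is asymptotic to $e^{2\beta}T$. As $\lambda\to0$, this is the formula of \cite{KS1,KS2}. As $\lambda\to\infty$, it becomes
\begin{equation}\label{e_Tlarge}
T=(1+o(1))\,\pi\nu_0K^{2}e^{2\st K}.
\end{equation}

\subsection{Strategy}

When $\lambda$ is large, a typical interface has many unit steps, so the transition takes place far above the energy barrier. A classification of the configurations with energy at most $\Gamma$ is then of no use. We instead integrate out the small contours and cut each interface into independent blocks, following Dobrushin, Koteck\'y and Shlosman \cite{DKS}.

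The main step is a sharp lower bound on the Dirichlet form. We take an interface that fails to close by one unit, close it with an extra step, and move this step around the torus. Each turn lowers the interface by one row and restores its shape. This gives an exactly divergence-free flow, so no estimate on the relaxation of an interface is needed. We use the flow as a weighted family of paths, in the spirit of \cite{BK}. For solid-on-solid interfaces, it is related to the stationary current of the growth process in \cite{Ba}.

\section{Models}

\subsection{Ising and Potts models}

\subsubsection*{Gibbs measure}
Fix $q\ge2$. Let $S=\mathbb{Z}/q\mathbb{Z}$, $\Lambda=\mathbb{T}_K\times\mathbb{T}_L$ and $\mathcal{X}=S^{\Lambda}$. Rows have $K$ sites and columns have $L$ sites. Put
\[
H(\sigma)=\sum_{\{x,y\}:\,x\sim y}\mathbf{1}\{\sigma(x)\ne\sigma(y)\},\qquad \mu(\sigma)=Z^{-1}e^{-\beta H(\sigma)}.
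\]
The ground state with constant spin $a$ is denoted by $\mathbf{a}$.

\subsubsection*{Contours and phases}
We regard sites as unit squares. The words \emph{edge} and \emph{vertex} refer to their sides and corners. A \emph{cycle} is an antisymmetric $S$-valued function on oriented edges with zero divergence. For a cycle $\gamma$, let $|\gamma|$ be the number of edges in its support, and let $V(\gamma)$ be the set of their endpoints. Each configuration defines a cycle $\partial\sigma$, the spin on the right of an edge minus the spin on its left, and $H(\sigma)=|\partial\sigma|$.

A \emph{contour} is a non-zero cycle with connected support. Every cycle splits uniquely into vertex-disjoint contours. A contour $\eta$ is \emph{small} if $|\eta|\le\sqrt K$, and \emph{large} otherwise. A small contour equals $\partial\phi_\eta$ for a unique $\phi_\eta\in\mathcal X$ vanishing outside its bounding box. For a family $\omega$ of small contours, put $\phi_\omega=\sum_{\eta\in\omega}\phi_\eta$. If $\omega$ consists of the small contours of $\sigma$, we call $\sigma^*=\sigma-\phi_\omega$ the \emph{skeleton} of $\sigma$. The \emph{phases} are
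\[
\V_a=\{\sigma:\sigma^*=\mathbf{a}\},\qquad \mu_a=\mu(\,\cdot\mid\V_a),\qquad \V_B=\bigcup_{b\in B}\V_b .
\]

\subsubsection*{Surface tension}
Let $Z^{\rm tw}$ be the partition function in which $\sigma(y)$ is replaced by $\sigma(y)+1$ in the terms of $H$ across one horizontal seam. The surface tension is
\begin{equation}\label{e_st}
\st=-\lim_{K=L\to\infty}K^{-1}\log(Z^{\rm tw}/Z).
\end{equation}
We show in Section \ref{s_int} that the limit exists for large $\beta$ and that
\begin{equation}\label{e_stexp}
\st=\beta-2e^{-\beta}+O(e^{-2\beta}).
\end{equation}
For $q=2$, Onsager's solution \cite{On} gives $\st=\beta+\log\tanh(\beta/2)$.

\subsection{Reversible and non-reversible dynamics}

A \emph{flip} changes the spin at one site. The \emph{MH dynamics} performs each flip $\sigma\to\zeta$ at rate $\exp\{-\beta[H(\zeta)-H(\sigma)]_+\}$.

For $q\ge3$, we also consider the \emph{cyclic dynamics} of \cite{KS1}. The \emph{orbit} $O$ of $\sigma$ at $x$ consists of the $q$ configurations that agree with $\sigma$ off $x$. The jump $\sigma\to\sigma+\mathbf{1}_x$ has rate $\exp\{-\beta[\max_OH-H(\sigma)]\}$.

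Both dynamics preserve $\mu$. We write $\sigma(t)$ for either process and $\tau_{\mathcal B}$ for the hitting time of $\mathcal B$. We put $T_\star=T$ for the MH dynamics and $T_\star=e^{2\beta}T$ for the cyclic dynamics.

\section{Main Results}

All asymptotic statements refer to an arbitrary sequence of parameters with
\begin{equation}\label{e_reg}
\beta\to\infty,\qquad K\to\infty,\qquad K\le L\le e^{\sqrt K}.
\end{equation}
Equivalently, the errors are uniformly small once $\beta$ and $K$ both exceed a threshold. We write $\ep=e^{-\beta}$. The constants $C,c>0$ depend only on $q$, and inequalities are asserted for large $\beta$ and $K$. Note that $\log T=(2+o(1))\beta K$.

\subsection{Eyring--Kramers law}

Fix $a\in S$ and a non-empty set $B\subseteq S\setminus\{a\}$.

\begin{thm}[Transitions between phases]\label{t_EK}
For both dynamics,
\[
\E_{\mu_a}[\tau_{\V_B}]=(1+o(1))\,T_\star/|B|.
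\]
\end{thm}

The ground states can replace the phases up to a sharp threshold.

\begin{thm}[Transitions between ground states]\label{t_GS}
Fix $c_0>0$.
\begin{enumerate}
\item If $(q-1)L\le(2-c_0)\beta e^{4\beta}$, then for both dynamics,
\[
\E_{\mathbf a}[\tau_{\{\mathbf b:\,b\in B\}}]=(1+o(1))\,T_\star/|B|.
\]
\item If $(q-1)L\ge(2+c_0)\beta e^{4\beta}$, then $\E_{\mathbf a}[\tau_{\mathbf b}]/T\to\infty$ for the MH dynamics and $b\ne a$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c_conj}
Suppose that $L\ll e^{4\beta}$. For both dynamics, $\E_{\mathbf a}[\tau_{\mathbf b}]=(\frac{\nu_0}{4}+o(1))e^{\Gamma\beta}$ holds if and only if $Ke^{-\beta}\to0$. If $Ke^{-\beta}\to\infty$, then $e^{-\Gamma\beta}\E_{\mathbf a}[\tau_{\mathbf b}]\to0$. In particular, the conjecture of \cite{KS2} is false on the square lattice.
\end{cor}

\begin{proof}
By Theorem \ref{t_GS} and \eqref{e_stexp},
\[
e^{-\Gamma\beta}\E_{\mathbf a}[\tau_{\mathbf b}]=\frac{\nu_0}{4}\cdot\frac{\lambda}{I_0(2\lambda)I_1(2\lambda)}\cdot e^{O(\ep\lambda)+o(1)}.
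\]
The middle factor tends to $1$ as $\lambda\to0$, is less than $1$ for $\lambda>0$, and is $O(\lambda^2e^{-4\lambda})$ as $\lambda\to\infty$.
\end{proof}

\subsection{Markov chain model reduction}

Let $\Psi=a$ on $\V_a$, and let $\Psi$ take an additional value off $\V_S$.

\begin{thm}\label{t_MC}
For both dynamics started from $\mu_a$, the process $\Psi(\sigma(tT_\star))$ converges in finite-dimensional distributions to the Markov chain on $S$ that starts at $a$ and has all jump rates equal to $1$.
\end{thm}

\subsection{Spectral gap and mixing time}

\begin{thm}\label{t_gap}
For the MH dynamics and fixed $\alpha\in(0,1-1/q)$, the spectral gap and the total variation mixing time satisfy
\[
\mathrm{gap}=(1+o(1))\frac qT,\qquad t_{\rm mix}(\alpha)=(1+o(1))\frac Tq\log\frac{q-1}{q\alpha}.
\]
\end{thm}

Since the errors are uniform, \eqref{e_Tlarge} gives the following statement at fixed temperature.

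\begin{cor}\label{c_fixed}
For every $\alpha>0$ there is $\beta_0$ such that, for each fixed $\beta\ge\beta_0$ and all sufficiently large $L$, the MH dynamics on the $L\times L$ torus satisfies
\[
(1-\alpha)\frac{\pi}{2q}L^2e^{2\st L}\le\mathrm{gap}^{-1}\le(1+\alpha)\frac{\pi}{2q}L^2e^{2\st L}.
\]
\end{cor}

We do not prove that $\mathrm{gap}^{-1}/(L^2e^{2\st L})$ converges at fixed $\beta$. We expect a limit involving the interface mobility of \cite{Sp}. Our arguments also do not reach all subcritical temperatures, and they do not refine the constant $\kappa(K,L)$ of \cite{KS1} at fixed $K$.

\section{General Strategy}\label{s_strat}

\subsection{Preliminaries}

Norms and inner products are those of $L^2(\mu)$. Let $\mathcal L$ be the generator of the MH dynamics, or $\ep^{-2}$ times the generator of the cyclic dynamics, so that the time scale is $T$ in both cases. Put $\mathcal D(g)=\langle g,-\mathcal Lg\rangle$.

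A \emph{pair} $\{\sigma,\zeta\}$ consists of two configurations that differ by a flip. Pairs and orbits carry the conductances
\[
c(\{\sigma,\zeta\})=\min\{\mu(\sigma),\mu(\zeta)\},\qquad c(O)=\ep^{-2}\min_O\mu .
\]
The Dirichlet form of the MH dynamics is
\[
D(f,g)=\sum_{\{\sigma,\zeta\}}c(\{\sigma,\zeta\})[f(\sigma)-f(\zeta)][g(\sigma)-g(\zeta)],\qquad D(f)=D(f,f).
\]
For the cyclic dynamics, with $x$ the site of $O$,
\begin{equation}\label{e_cyc}
\langle f,-\mathcal Lg\rangle=\sum_Oc(O)\sum_{\sigma\in O}f(\sigma)[g(\sigma)-g(\sigma+\mathbf 1_x)].
\end{equation}
Of two distinct spins, one is carried by at most two neighbors of $x$. Hence $c(\{\sigma,\zeta\})\le c(O)$ whenever $\{\sigma,\zeta\}\subset O$, as observed in \cite{KS1}. For the cyclic dynamics it follows that
\begin{equation}\label{e_comp}
\mathcal D(g)\ge c\sum_Oc(O)(\osc_Og)^2\ge cD(g).
\end{equation}

For $u,v\in\mathbb R^S$ and $f:\mathcal X\to\mathbb R$, put $\bar f_a=\mu_a(f)$ and
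\[
Ju=\sum_au_a\mathbf 1_{\V_a},\qquad Q(u,v)=\frac1{qT}\sum_{\{a,b\}}(u_a-u_b)(v_a-v_b),\qquad Q(u)=Q(u,u).
\]

\subsection{Main estimates}

The errors in the following three propositions are uniform in $f$, $g$ and $u$. Their proofs occupy Sections \ref{s_small}--\ref{s_flow}.

\begin{prop}\label{p_P}
Put $\theta=e^{-\beta K/q}T$ and $\Xi=1/\mu_a(\mathbf a)$.
\begin{enumerate}
\item $\mu(\V_a)=1/q+o(1)$ and $\log\Xi=(q-1+o(1))KL\ep^4$.
\item $\Var_{\mu_a}(f)\le C^KD(f)$.
\item $\|f-J\bar f\|^2\le\theta D(f)+o(1)\max_a\bar f_a^{\,2}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p_up}
There is a linear map $u\mapsto h_u$ such that $h_u=u_a$ on $\V_a$, $\min u\le h_u\le\max u$, and
\begin{enumerate}
\item $D(h_u)\le(1+o(1))Q(u)$;
\item $\langle h_u,-\mathcal Lg\rangle=D(h_u,g)+o(1)[Q(u)\mathcal D(g)]^{1/2}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p_low}
For every $f$, we have $D(f)\ge(1-o(1))Q(\bar f)$.
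\end{prop}

By Proposition \ref{p_low}, the quadratic form $D(f)-(1-o(1))Q(\bar f)$ is non-negative. Its value at $h_u$ is $o(Q(u))$. The Cauchy--Schwarz inequality for this form, Proposition \ref{p_up}-(2) and \eqref{e_comp} therefore give, for both dynamics,
\begin{equation}\label{e_key}
\langle h_u,-\mathcal Lg\rangle=Q(u,\bar g)+o(1)[Q(u)\mathcal D(g)]^{1/2}.
\end{equation}
This plays the role of the $H^1$-approximation in \cite{KS1}.

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{t_EK} and \ref{t_GS}]
Let $\mathcal B$ be the target set, and let $g$ be its mean hitting time for the generator $\mathcal L$. Then $g=0$ on $\mathcal B$, $-\mathcal Lg=1$ elsewhere, and $\mathcal D(g)=\mu(g)$.

In Theorem \ref{t_EK}, we have $\bar g_b=0$ for $b\in B$. In Theorem \ref{t_GS}-(1), Proposition \ref{p_P} gives
\begin{equation}\label{e_point}
|g(\mathbf b)-\bar g_b|^2\le\Xi\,C^KD(g)=o(T)D(g)\qquad\text{for all }b\in S.
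\end{equation}
In both cases, Propositions \ref{p_P} and \ref{p_low} imply $\|g\|^2\le CT\mathcal D(g)\le CT\|g\|$. Thus $\mathcal D(g)\le CT$, and $\bar g_b=o(T)$ for $b\in B$.

For any $a\notin B$, apply \eqref{e_key} with $u=\mathbf 1_a$. Since $h_u$ vanishes on $\mathcal B$, the left-hand side is $\mu(h_u)=1/q+o(1)$. Hence
\[
\sum_{b\in S}(\bar g_a-\bar g_b)=(1+o(1))T\qquad\text{for all }a\notin B.
\]
The solution is $\bar g_a=(1+o(1))T/|B|$. Together with \eqref{e_point}, this proves Theorems \ref{t_EK} and \ref{t_GS}-(1).

For Theorem \ref{t_GS}-(2), symmetry and the commute time identity show that $2\E_{\mathbf a}[\tau_{\mathbf b}]$ is the reciprocal of the capacity between $\mathbf a$ and $\mathbf b$. This capacity is at most $D(\mathbf 1_{\mathbf a})\le qKL/\Xi=o(1/T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_MC}]
We use resolvents, as in \cite{LMS}. Let $\mathfrak L$ generate the limiting chain. For $w\in\mathbb R^S$, let $g=g_w$ solve $(1-T\mathcal L)g=J(1-\mathfrak L)w$. Then $\|g\|^2+T\mathcal D(g)=O(1)$, so $\|g-J\bar g\|\to0$ by Proposition \ref{p_P}. Testing the equation against $h_u$ and using \eqref{e_key} gives $\bar g\to w$. Hence $\|g_w-Jw\|\to0$ and $\|T\mathcal Lg_w-g_{\mathfrak Lw}\|\to0$. By Duhamel's formula,
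\begin{equation}\label{e_semi}
\|e^{tT\mathcal L}Jw-Je^{t\mathfrak L}w\|\to0 .
\end{equation}
The Markov property and the bound $\mu_a\le2q\mu$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_gap}]
The quantity $TQ(u)/q$ is the variance of $u$ under the uniform law on $S$. Testing with $h_u$ gives $\mathrm{gap}\le(1+o(1))q/T$. Conversely, shift $f$ so that $\sum_a\bar f_a=0$. Propositions \ref{p_P} and \ref{p_low} then give $\Var_\mu(f)\le\|f\|^2\le(1+o(1))TD(f)/q$.

Let $p_t$ be the density of $\sigma(t)$ with respect to $\mu$, for any initial state. Then $\|p_0\|^2\le e^{C\beta KL}$ and $\frac{d}{dt}\|p_t\|^2=-2D(p_t)$. Proposition \ref{p_P}-(3) gives $\|p_t\|^2\le2\theta D(p_t)+C$. So $\|p_{t_1}\|\le C$ at $t_1=C\beta KL\theta$, and $D(p_{t_2})\le C(\theta T)^{-1/2}$ at $t_2=t_1+(\theta T)^{1/2}=o(T)$. Thus $\|p_{t_2}-J\bar p_{t_2}\|\to0$.

By \eqref{e_semi} and reversibility, the total variation distance from $\mu$ at time $t_2+tT$ is at most $(1-1/q)e^{-qt}+o(1)$. The initial law $\mu_a$ attains this value at time $tT$.
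\end{proof}

\section{Energy Landscape Analysis: Small Contours}\label{s_small}

\subsection{Contour representation}

For a set $A$ of vertices, let $\Xi(A)=\sum_\omega\ep^{|\omega|}$. The sum runs over the families of vertex-disjoint small contours that avoid $A$, and $|\omega|$ is the total length. Let $\pi_A$ be the corresponding probability measure. Note that $\Xi(\emptyset)=\Xi$. For a skeleton $\xi$, write $V(\xi)=V(\partial\xi)$. With $\mu_*=\mu(\V_a)$, for $\omega$ avoiding $V(\xi)$ we have
\begin{equation}\label{e_W}
\mu(\xi+\phi_\omega)=\mu_*W(\xi)\,\pi_{V(\xi)}(\omega),\qquad W(\xi):=\ep^{H(\xi)}\,\Xi(V(\xi))/\Xi\le\ep^{H(\xi)}.
\end{equation}
At most $C^n$ contours of length $n$ contain a given vertex, and every contour has length at least $4$. Consequently, for $A\subseteq A'$,
\begin{equation}\label{e_dom}
\pi_{A'}\le\frac{\Xi(A)}{\Xi(A')}\pi_A\le(1+C\ep^4)^{|A'\setminus A|}\pi_A,\qquad\pi_A(\omega\supseteq\omega_0)\le\ep^{|\omega_0|}.
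\end{equation}
A skeleton with energy $n$ has at most $n/\sqrt K$ contours, and $(KL)^{n/\sqrt K}\le e^{2n}$. So there are at most $C^n$ such skeletons for $n\ge1$, and
\begin{equation}\label{e_Peierls}
\sum_{\xi:\,H(\xi)\ge n}\ep^{H(\xi)}\le(C\ep)^n.
\end{equation}

\subsubsection*{Cluster expansion}
We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. Suppose that $\sum_\eta\ep^{|\eta|}e^{|\eta|+d|\eta|}\le|\eta'|$ for each contour $\eta'$, where the sum is over the contours meeting $\eta'$. Then the logarithm of the partition function of any finite system of contours is a sum over its connected subfamilies. Each term depends only on its subfamily. The absolute values of the terms meeting $\eta'$, multiplied by $e^{d\cdot(\text{total length})}$, sum to at most $|\eta'|$.

The hypothesis holds with $d=\beta-C$. Grouping terms by the union $X$ of their supports gives
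\begin{equation}\label{e_KP}
\log\Xi(A)=\sum_{X:\,V(X)\cap A=\emptyset}\Phi^\Lambda(X),\qquad|\Phi^\Lambda(X)|\le(C\ep)^{|X|}.
\end{equation}
Let $\Phi$ be the corresponding function for all finite contours in the plane. It obeys the same bound, is invariant under lattice symmetries, and agrees with $\Phi^\Lambda$ when $|X|\le\sqrt K$. We call $X$ a \emph{cluster} if $\Phi(X)\ne0$. A cluster is connected and is a union of supports of contours. Hence it crosses each row either not at all or at least twice.

\subsection{Local moves}

Since $H$ is subadditive, for $\sigma=\xi+\phi_\omega$ with skeleton $\xi$ and for any configuration $\xi'$,
\begin{equation}\label{e_sub}
H(\xi'+\phi_\omega)-H(\sigma)\le H(\xi')-H(\xi).
\end{equation}
We shall also use the following rule.
\begin{itemize}
\item[\textbf{(E)}] Setting a site to $a$ does not increase the energy if its left and upper neighbors have spin $a$.
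\end{itemize}
Apply (E) to $\phi_\eta$, column by column from the left, and from top to bottom in each column. If $\eta$ is a small contour of $\sigma$, this joins $\sigma$ to $\sigma-\phi_\eta$ by at most $|\eta|^2$ flips, with energy never above $H(\sigma)$.

\begin{lem}\label{l_move}
Let $\chi,\chi'\in\mathcal X$ differ at one site, and let $\chi_z,\chi_z'$ be their translates by $z\in\Lambda$. Let $\rho_z\le\kappa\mu$ be measures with $\sum_z\rho_z(\mathcal X)\le M$. Suppose that $H(\sigma+\chi_z)$ and $H(\sigma+\chi_z')$ are at most $H(\sigma)+\Delta$ whenever $\rho_z(\sigma)>0$. Put $G_z(\sigma)=|f(\sigma+\chi_z)-f(\sigma+\chi'_z)|$. Then
\[
\sum_z\rho_z(G_z^2)\le2\kappa e^{\beta\Delta}D(f),\qquad\sum_z\rho_z(G_z)\le[2\kappa e^{\beta\Delta}MD(f)]^{1/2}.
\]
\end{lem}

\begin{proof}
The map $(z,\sigma)\mapsto\{\sigma+\chi_z,\sigma+\chi'_z\}$ is at most two-to-one, and $\mu(\sigma)$ is at most $e^{\beta\Delta}$ times the conductance of this pair. The second bound follows by the Cauchy--Schwarz inequality.
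\end{proof}

For a function $g$ of $\omega$, put $\nabla_\eta g(\omega)=\mathbf 1\{\eta\in\omega\}[g(\omega)-g(\omega\setminus\{\eta\})]$. Let $d(v,\eta)$ be the graph distance from $v$ to $V(\eta)$.

\begin{lem}\label{l_screen}
For every set $A$ and vertex $v\notin A$,
\[
|\pi_A(g)-\pi_{A\cup\{v\}}(g)|\le2\sum_\eta e^{-d(v,\eta)}\pi_A(|\nabla_\eta g|).
\]
\end{lem}

\begin{proof}
We use downward induction on $|A|$. Let $p_\eta=\pi_A(\eta\in\omega)$. Conditioning on the contour through $v$ gives
\[
\pi_A(g)-\pi_{A\cup\{v\}}(g)=\sum_{\eta\ni v}\pi_A(\nabla_\eta g)+\sum_{\eta\ni v}p_\eta\big[\pi_{A\cup V(\eta)}(g)-\pi_{A\cup\{v\}}(g)\big].
\]
Write the last bracket as a telescoping sum, adding the vertices $u$ of $\eta$ one at a time, and apply the induction hypothesis. Each intermediate set $A'$ satisfies $p_\eta\pi_{A'}\le\ep^{|\eta|}\pi_A$, because $p_\eta\le\ep^{|\eta|}\Xi(A')/\Xi(A)$. Also $d(u,\eta')\ge d(v,\eta')-|\eta|$. The total coefficient of $\pi_A(|\nabla_{\eta'}g|)$ is therefore at most
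\[
\mathbf 1\{v\in V(\eta')\}+2e^{-d(v,\eta')}\sum_{\eta\ni v}|\eta|(e\ep)^{|\eta|}\le2e^{-d(v,\eta')}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p_P}}

(1) The first claim follows from \eqref{e_Peierls}. The second follows from \eqref{e_KP}, since each unit square contributes $\log(1+(q-1)\ep^4)$ and all other clusters are longer.

(2) Consider the dynamics of \cite{FFG}, in which each contour dies at rate $1$ and a compatible small contour $\eta$ is born at rate $\ep^{|\eta|}$. It is reversible for $\pi_\emptyset$. Measure the distance between two families by the total length of their symmetric difference. Under the basic coupling from $(\omega,\omega\cup\{\eta\})$, this distance has drift at most $-|\eta|+C\ep^4|\eta|\le-|\eta|/2$. Evaluating an eigenfunction at an adjacent pair that attains its Lipschitz constant shows that the spectral gap is at least $1/2$. Thus
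\[
\Var_{\pi_\emptyset}(g)\le2\sum_\eta\pi_\emptyset\big((\nabla_\eta g)^2\big).
\]
Take $g(\omega)=f(\mathbf a+\phi_\omega)$. By (E) and Lemma \ref{l_move}, each term is at most $C|\eta|^4D(f)$. There are at most $KLC^{\sqrt K}$ terms.

(3) Let $\sigma=\xi+\phi_\omega\notin\V_S$. Choose a most frequent spin $a$ of $\xi$ in row $0$, and a site $(k,0)$ with this spin. Set the sites of $\xi$ to $a$ row by row upwards from row $0$, going rightwards from column $k$ in each row. Adding $\phi_\omega$ gives a path from $\sigma$ to $\sigma^\circ=\mathbf a+\phi_\omega$.

In row $0$, disagreements between horizontal neighbors do not increase. At most $(1-1/q)K$ sites change, and each adds at most $2$ to the energy. In a later row, each site copies the site below it, so disagreements between vertical neighbors do not increase. Those between horizontal neighbors exceed their initial number by at most $2$, and vanish when the row is complete. By \eqref{e_sub}, the energy stays below $H(\sigma)+\Delta$, where $\Delta=2(1-1/q)K+2$.

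Consider the step at a site $x$. Let $U$ be the set of sites treated up to and including $x$, and let $m$ be the number of edges of $\partial\xi$ between two sites of $U$. The boundary of $U$ has at most $2K+2$ edges. So both configurations of the step have energy at most $H(\sigma)-m+2K+6$. Each component of the $m$ edges either is a large contour or meets the boundary of $U$. Hence, given $a,k,x,m$, there are at most $C^{m+K}$ possibilities for $\xi|_U$. Once $\xi|_U$ is fixed, the step has the form $\sigma+\chi\to\sigma+\chi'$ with fixed $\chi,\chi'$. Lemma \ref{l_move} gives
\begin{align*}
\sum_{\sigma\notin\V_S}\mu(\sigma)[f(\sigma)-f(\sigma^\circ)]^2&\le C(KL)^3\sum_{m\ge0}C^{m+K}e^{\beta\min\{\Delta,\,2K+6-m\}}D(f)\\
&\le C^Ke^{\beta\Delta}D(f)=o(\theta)D(f).
\end{align*}
By \eqref{e_Peierls}, $\sum_{\sigma\notin\V_S}\mu(\sigma)f(\sigma^\circ)^2=o(1)\mu(f^2\mathbf 1_{\V_S})$. These two bounds and (2) prove (3). \qed

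\section{Energy Landscape Analysis: Interfaces}\label{s_int}

\subsection{Animals}

We first make the cluster weights positive, by the device of \cite{DKS}. For a cycle $\gamma$ and a cluster $X$, let $k(X,\gamma)=\sum_{v\in V(X)}\deg_\gamma(v)$ and
\[
\psi(X,\gamma)=|\Phi(X)|\,k(X,\gamma)-\Phi(X)\mathbf 1\{k(X,\gamma)>0\}\ge0.
\]
Put $\bar\ep=\ep\exp\{-2\sum_{X\ni v}|\Phi(X)|\}=\ep(1+O(\ep^4))$, where $v$ is any vertex of the plane. For a set $\mathscr X$ of clusters that meet $\gamma$, define
\[
w(\gamma,\mathscr X)=\bar\ep^{\,|\gamma|}\prod_{X\in\mathscr X}(e^{\psi(X,\gamma)}-1).
\]
If $H(\xi)\le3K$, then \eqref{e_KP} gives
\begin{equation}\label{e_animal}
W(\xi)=(1+o(1))\,\bar\ep^{\,H(\xi)}\prod_Xe^{\psi(X,\partial\xi)}=(1+o(1))\sum_{\mathscr X}w(\partial\xi,\mathscr X),
\end{equation}
where only clusters with at most $\sqrt K$ edges are used. The logarithm of the error factor is $O(K(C\ep)^{\sqrt K})$.

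If $\gamma$ is a contour, we call $(\gamma,\mathscr X)$ an \emph{animal}, of \emph{size} $|\gamma|+\sum_{X\in\mathscr X}|X|$. At most $C^n$ animals of size $n$ contain a given vertex, and each has weight at most $(C\ep)^n$.

\subsection{Blocks and words}

A \emph{line} is a vertical line of vertices, so columns lie between consecutive lines. The \emph{flux} of a cycle is the sum of its values on the rightward edges in a column; it is the same for all columns.

Consider an animal on the cylinder $\mathbb T_K\times\mathbb Z$ whose contour has spin $b$ far below it and spin $a\ne b$ far above it. A column is a \emph{cut} if it contains exactly one horizontal edge of $\gamma$ and none of any cluster. The cuts divide the animal into connected pieces, which we call \emph{blocks} and regard up to translation. Each block includes half of each of its two cut edges.

A block $B$ has a \emph{width} $n(B)$, which is its number of lines, and a \emph{height} $h(B)$, which is its exit level minus its entry level. Its \emph{excess} $e(B)$ is its size minus its width. The weight of the animal is the product of the weights of its blocks. Permuting spins shows that these weights do not depend on $a$ and $b$.

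A \emph{word} is a sequence of blocks glued along their cut edges. Width, height and excess are additive. A \emph{cyclic word} is a partition of the $K$ lines into arcs, with a block of matching width on each arc. An animal with a cut is the same thing as a cyclic word of height $0$ together with a vertical position.

\begin{lem}\label{l_block}
\begin{enumerate}
\item A block satisfies $n(B)\le e(B)+1$ and $w(B)\le\bar\ep^{\,n(B)}(C\ep)^{e(B)}$. There are at most $C^{e+1}$ blocks of excess $e$.
\item If a column of $B$ contains $k$ horizontal edges of its contour, then $e(B)\ge2(k-1)$.
\item If a word enters at level $y_l$, leaves at level $y_r$ and has a vertex at level $y$, then its excess is at least $|y_l-y|+|y_r-y|$.
\end{enumerate}
\end{lem}

\begin{proof}
Every interior column of a block contains an excess edge. This and the count of animals give (1). In (2), there are $k-1$ excess horizontal edges, and connectivity requires at least $k-1$ vertical edges. In (3), the contour crosses every row between $y_l$ and $y_r$. Any other row met by the word is crossed at least twice, either by a cluster or by the contour, whose net flow across that row is zero.
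\end{proof}

Thus there is a single block of excess $0$, which we call \emph{flat}. The blocks of excess $1$ are the two \emph{kinks}, of width $1$ and height $\pm1$.

For now, define $\st$ by $\sum_Bw(B)e^{\st n(B)}=1$. We identify it with \eqref{e_st} below. In terms of $y=\bar\ep e^{\st}$, the equation reads $y(1+2\bar\ep)+O(\ep^2)=1$. This proves \eqref{e_stexp}. The numbers $p(B)=w(B)e^{\st n(B)}$ form a probability distribution with $p(B)\le(C\ep)^{e(B)}$, and each kink has probability $\ep+O(\ep^2)$. Put
\[
z_j=e^{-\st K}e^{-2\lambda}I_j(2\lambda).
\]
The standard asymptotics of $I_0$ and $I_1$, and the definition \eqref{e_T}, give
\begin{equation}\label{e_z}
z_0\asymp\frac{e^{-\st K}}{\sqrt{1+\lambda}},\qquad\frac{\ep z_0}{z_1}\asymp\max\Big\{\ep,\frac1K\Big\}=o(1),\qquad\frac1T=\frac{4\ep z_0z_1}{\nu_0K}.
\end{equation}

\begin{lem}\label{l_word}
\begin{enumerate}
\item The cyclic words of any given height that contain a given word $P$ at a given place have total weight at most $Cn(P)(C\ep)^{e(P)}z_0$.
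\item For $j\in\{0,\pm1\}$, the cyclic words of height $j$ have total weight $(1+o(1))z_{|j|}$.
\item The cyclic words of height $0$ with a given kink on a given line have total weight $(1+o(1))\ep z_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The words of width $n$ and height $j$ have total weight $e^{-\st n}u(n,j)$, where $u(n,j)$ is the probability that the random walk with steps $(n(B),h(B))$ and law $p$ visits $(n,j)$. By reflection symmetry,
\[
\sum_{n,j}u(n,j)s^ne^{ijt}=\frac1{1-G(s,t)},\qquad G(s,t)=\sum_Bp(B)s^{n(B)}\cos(h(B)t).
\]
Note that $1-\cos ht\le h^2(1-\cos t)$. For complex $|s|\le3$, we therefore have $G(s,t)=s+O(\ep)$ and
\[
G(s,0)-G(s,t)=2\ep(1-\cos t)(s+O(\ep)).
\]
By Rouch\'e's theorem, $1-G(\cdot,t)$ has exactly one zero $s_t$ in $|s|\le2$, and it is real. Since $G(1,0)=1$ and $\partial_sG=1+O(\ep)$ there, we get $\log s_t=2\ep(1-\cos t)(1+O(\ep))$. On the circle $|s|=2$, we have $(1-G)^{-1}=(1-s)^{-1}+O(\ep)$, and $s^{-n-1}(1-s)^{-1}$ has integral zero. The residue theorem gives
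\begin{align*}
\sum_ju(n,j)e^{ijt}&=(1+O(\ep))s_t^{-n}+O(\ep2^{-n})\\
&=e^{-2n\ep(1-\cos t)}+O\big(\ep e^{-n\ep(1-\cos t)}+\ep2^{-n}\big).
\end{align*}
By Fourier inversion, uniformly in $n$ and $j$,
\[
u(n,j)=e^{-2n\ep}I_j(2n\ep)+O\big(\ep(1+n\ep)^{-1/2}\big).
\]
In particular, $u(K-n,j)\le Cn(1+\lambda)^{-1/2}$ for $1\le n\le K$, which proves (1). Also $e^{-\st K}u(K-1,j)=z_{|j|}+O(\ep z_0)$, which with \eqref{e_z} proves (3). For (2), split according to the block containing line $0$. The flat block gives the main term, and the others contribute $O(\ep z_0)$ by (1).
\end{proof}

\subsubsection*{Identification of the surface tension}
Let $K=L$. Then $Z^{\rm tw}/q$ is the sum of $\ep^{|\gamma|}$ over the cycles with flux $1$ through columns and flux $0$ through rows. Sum out the small contours as in \eqref{e_W}. Large contours of total length above $1.2K$, and animals of size above $1.2K$, contribute $o(z_0)$ by the counting bounds. In every other term, exactly one contour has non-zero flux. Additional large contours change the sum by a factor of at most $1+K^2(C\ep)^{\sqrt K}$. Words containing a cluster with more than $\sqrt K$ edges have weight $o(z_0)$ by Lemma \ref{l_word}-(1). Hence \eqref{e_animal} and Lemma \ref{l_word}-(2) give
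\[
Z^{\rm tw}/Z=(1+o(1))Kz_0 .
\]
The two sides are thus within a factor $2$ whenever $\beta$ and $K$ exceed a constant. Fixing $\beta$ and letting $K\to\infty$ proves \eqref{e_st}.

\section{Test Functions}\label{s_test}

In this section we prove Proposition \ref{p_up}.

\subsection{Construction}

Put $\delta=\min\{\beta,K\}^{-1/4}$, and let $\mathcal G$ be the set of skeletons with energy at most $(2+\delta)K$. As in \cite{NZ}, a monochromatic row or column is called a \emph{bridge}.

Suppose that $\xi\in\mathcal G$ has no bridge column. Then it has at least $2K$ horizontal edges and at most $\delta K$ vertical edges, so all but $\delta L/2$ rows are bridges. Some column contains exactly two edges, so the bridges carry at most two spins. The transposed statements hold if $\xi$ has no bridge row, which requires $L\le(1+\delta)K$. If $\xi$ has bridges in both directions, they all carry the same spin.

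Order each pair of distinct spins arbitrarily as $(a,b)$. Let $N(\xi)=N_{ab}(\xi)$ count the sites $x$ such that either
\begin{itemize}
\item at least three neighbors of $x$ have spin $b$, or
\item exactly two neighbors have spin $b$, and $\xi(x)\in\{b,b+1,\dots,a-1\}$.
\end{itemize}
On $\mathcal G$, this differs from the number of $b$-sites by at most $6K$. A site with spin $a$ or $b$ that agrees with at least two of its neighbors is counted exactly when its spin is $b$. Let $\Upsilon$ equal $0$ up to $4\delta$, equal $1$ from $1-4\delta$ on, and be linear in between.

\begin{defn}
For $\xi=\sigma^*$, put
\[
h_u(\sigma)=\begin{cases}
u_a&\text{if $\xi\in\mathcal G$ and all its bridges have spin $a$},\\
u_a+(u_b-u_a)\Upsilon(N_{ab}(\xi)/KL)&\text{if $\xi\in\mathcal G$ has bridges of spins $a$ and $b$},\\
u_0&\text{if }\xi\notin\mathcal G.
\end{cases}
\]
\end{defn}

This is linear in $u$, equals $u_a$ on $\V_a$, and lies between $\min u$ and $\max u$. We may assume that $\osc u=1$, so that $Q(u)\asymp1/T$.

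A \emph{horizontal band} is a skeleton in $\mathcal G$ with at least $\delta L$ bridge rows of each of two spins. A \emph{vertical band} has at least $\delta K$ bridge columns of each of two spins.

\begin{lem}\label{l_band}
Let $\{\sigma,\zeta\}$ be a pair with $\sigma^*,\zeta^*\in\mathcal G$ and $h_u(\sigma)\ne h_u(\zeta)$. Then $\sigma^*$ and $\zeta^*$ are bands with the same direction and the same spins $a,b$, and
\[
|h_u(\sigma)-h_u(\zeta)|\le(1+o(1))\,|u_a-u_b|\,|N(\sigma^*)-N(\zeta^*)|/KL.
\]
\end{lem}

\begin{proof}
The contours that do not touch the flipped site are common to $\sigma$ and $\zeta$. So the skeletons agree outside a box of side $2\sqrt K=o(\delta K)$.

Suppose that one of them has no bridge column. If it has $2\delta L$ bridge rows of each of two spins, the conclusion follows. Otherwise both skeletons have $(1-3\delta)L$ bridge rows of a single spin $a$, and $h_u=u_a$ at both. The case of no bridge row is the same.

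Finally, suppose that both skeletons have bridges in both directions, necessarily of different spins. Then no row or column missing the box is a bridge, so their energy is at least $4K-8\sqrt K$. This is impossible in $\mathcal G$.
\end{proof}

\subsection{Dirichlet energy of the test function}

We treat pairs and, when $q\ge3$, orbits together, and call them \emph{cells}. We first consider horizontal bands.

\subsubsection*{Reduction to two interfaces}
Call a set \emph{negligible} if its measure is $o(\ep^2/(KLT))$. The cells meeting a negligible set have total conductance $o(1/T)$. Since $\delta\beta\to\infty$, \eqref{e_Peierls} shows that $\{\sigma^*\notin\mathcal G\}$ is negligible.

Two bridge rows of different spins divide the torus into two annuli. Each annulus contains a contour with non-zero flux, which we call an \emph{interface}. All other large contours have total length at most $\delta K$, so they are contractible. Call a band \emph{simple} if it has no other large contour.

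The interfaces of a simple band are separated on both sides by at least $\delta L>\sqrt K$ rows. So in \eqref{e_animal}, no cluster meets both, and the weight is a product over two animals. The terms of total size above $2.4K$ are negligible. Each remaining term consists of two cyclic words of height $0$, each with excess at most $0.4K$ and with $L$ possible vertical positions. Thus simple bands have total weight at most $CL^2z_0^2$.

Deleting a contractible large contour $\eta$ from a band gives a band, and multiplies $W$ by at least $\ep^{-|\eta|}$. Hence the non-simple bands have measure at most $KL^3(C\ep)^{\sqrt K}z_0^2$, which is negligible by \eqref{e_z}. By Lemma \ref{l_band}, only cells whose skeletons are all simple bands remain.

\subsubsection*{Principal cells}
Let $B_x$ be the closed $5\times5$ box of sites centered at $x$. Call $(\sigma,x)$ a \emph{corner} if
\begin{itemize}
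\item $\sigma^*$ is a simple band and no small contour meets $B_x$, and
\item over the five columns of $B_x$, one interface consists of five horizontal edges and one vertical edge, which is a side of $x$.
\end{itemize}
Exchanging $a$ and $b$ at $x$ gives another corner $(\zeta,x)$ of the same energy. We call $\{\sigma,\zeta\}$ a \emph{principal pair}. Its orbit is \emph{principal} if all the skeletons in it are simple bands. Corners of vertical bands are defined by transposition.

At a corner, every neighbor of $x$ agrees with two of its neighbors other than $x$. So only the contribution of $x$ to $N$ varies along the orbit. Consequently:
\begin{itemize}
\item[\textbf{(O)}] We have $|N(\sigma^*)-N(\zeta^*)|=1$. On a principal orbit, $h_u$ is constant on the arc from $\sigma$ up to but excluding $\zeta$, and on the arc from $\zeta$ up to but excluding $\sigma$.
\end{itemize}

\begin{lem}\label{l_nonp}
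The sum of $c(O)(\osc_Oh_u)^2$ over all non-principal cells $O$ is $o(1/T)$.
\end{lem}

\begin{proof}
Let $O$ be a cell at $x$ whose skeletons are simple horizontal bands and on which $h_u$ is not constant. Let $\sigma$ maximize $H$ on $O$. Then $c(O)=\ep^{2-r}\mu(\sigma)$, with $r=2$ for pairs and $r=4$ for orbits. One interface $\gamma$ of $\sigma$ touches $x$, since otherwise the skeleton would be constant on $O$.

Attach clusters to $\gamma$ as in \eqref{e_animal}, and let $P$ be the word formed by the blocks meeting the six lines of $B_x$. Let $e$ be the sum of $e(P)$ and the total length of the small contours meeting $B_x$.

\emph{Terms with $e\ge r$.} The blocks outside $P$ form a connected set of more than $\sqrt K$ edges, which is unaffected by a flip at $x$. So in any element of $O$, a small contour touching $x$ has length at most $C(e+1)$. It follows that $\osc_ON\le C(e+1)^2$.

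Given the column of $x$ and the word $P$, there are at most $C(e+1)$ choices of $x$. By Lemma \ref{l_word}, \eqref{e_dom} and Lemma \ref{l_band}, these terms contribute at most
\begin{equation}\label{e_defect}
\frac{\ep^{2-r}}{(KL)^2}\,KL^2z_0^2\sum_{e\ge r}C^{e+1}\ep^e\le\frac{C\ep^2z_0^2}{K}=o(1/T).
\end{equation}

\emph{Pairs with $e\le1$.} The word $P$ consists of flat blocks and at most one kink, and no small contour meets $B_x$. By maximality, $x$ agrees with at most two neighbors. So $(\sigma,x)$ is a corner, and the only flip at $x$ that does not raise the energy is the principal one.

\emph{Orbits with $e\le3$.} No small contour meets $B_x$, and $P$ has no cluster. If the sites in $P$ with spins other than $a,b$ occupy $i$ rows and $j$ columns, then $e\ge2i+j$. So there is at most one such site $y$. If $y$ exists, $P$ consists of the four sides of $y$ and two horizontal segments.

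We claim that $x=y$. A neighbor of $y$ agrees with two of its own neighbors, so giving it the spin of $y$ would raise the energy. Hence $x$ is not a neighbor of $y$. If $x$ and all its neighbors had spins in $\{a,b\}$, maximality would force $x$ to disagree with all four. Its column would then contain three horizontal edges, giving $e\ge4$. This proves the claim.

If the two segments are at the same level, three neighbors of $x$ share a spin, and $N$ is constant on $O$. Otherwise $O$ is principal.

For vertical bands, $L\le2K$ and the same argument applies with $K$ and $L$ exchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_up}]
(1) Each principal pair has two corners, and each vertical edge is a side of at most two corner sites. Corners whose vertical edge is not a kink block have $e\ge2$, and they are covered by \eqref{e_defect}. There are two interfaces, $K$ lines and two types of kink. By Lemma \ref{l_word}, the principal pairs in horizontal bands with spins $a,b$ contribute to $D(h_u)$ at most
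\[
(1+o(1))\frac{(u_a-u_b)^2}{(KL)^2}\,\mu_*L^2\cdot4K\ep z_1z_0+o(1/T)=\frac{4\ep z_0z_1}{qK}(u_a-u_b)^2+o(1/T).
\]
If $K=L$, vertical bands contribute the same amount. Now $z_0z_1/K\asymp\ep e^{-2\st K}(1+K\ep)^{-2}$. So if $K<L$, their bound is smaller by a factor $O(e^{-2\st})=o(1)$. Lemma \ref{l_nonp} and \eqref{e_z} now give (1).

(2) Only the cyclic dynamics needs an argument. Compare \eqref{e_cyc} with $D(h_u,g)$ orbit by orbit. On any orbit, both contributions are bounded by $Cc(O)\osc_Oh_u\osc_Og$. By Lemma \ref{l_nonp} and \eqref{e_comp}, the non-principal orbits give $o(1)[\mathcal D(g)/T]^{1/2}$.

On a principal orbit, $c(O)=c(\{\sigma,\zeta\})$. By (O), the inner sum in \eqref{e_cyc} telescopes to
\[
[h_u(\sigma)-h_u(\zeta)][g(\sigma)-g(\zeta)].
\]
This is the contribution of the principal pair to $D(h_u,g)$. The other pairs in that orbit have conductance $\ep^2c(O)$, and together they contribute $O(\ep^2)[D(h_u)\mathcal D(g)]^{1/2}$.
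\end{proof}

\section{Test Flow}\label{s_flow}

In this section we prove Proposition \ref{p_low}. Fix $f$ and distinct spins $a,b$. For a skeleton $\xi$, put $F(\xi)=\mu(f\mid\sigma^*=\xi)$.

\subsection{Construction}

\begin{defn}
A \emph{route} consists of a cyclic word $\hat\alpha$ of height $-1$ with spin $b$ below and $a$ above, a cyclic word $\alpha'$ of height $0$ with spin $a$ below and $b$ above, and a vertical position of $\alpha'$ in $\mathbb T_L$. Its weight is $\bar\ep\,w(\hat\alpha)w(\alpha')$.

Put $\ell=\max\{1,\beta^{-1}\log K\}$. The route is \emph{regular} if, for every $n$ and every arc of $n$ lines, the blocks of the two words meeting the arc have total excess at most $1.1\ell+n/100$.
\end{defn}

Given the arc, there are at most $C^{n+e}$ choices of these blocks with total excess $e$. By Lemma \ref{l_word}, the proportion of the weight carried by irregular routes is at most
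\[
\frac{Kz_0}{z_1}\sum_{n\ge1}\ \sum_{e>1.1\ell+n/100}C^n(C\ep)^e\le\frac{Kz_0}{z_1}\,\ep^\ell\sum_{n\ge1}(C\ep^{1/100})^n=o(1).
\]
Here we used $Kz_0/z_1\le C\ep^{-\ell}$, which follows from \eqref{e_z}. From now on all routes are regular. Their total weight is
\begin{equation}\label{e_mass}
\mm=(1+o(1))L\ep z_0z_1 .
\end{equation}

Regularity has the following consequences.
\begin{itemize}
\item[\textbf{(R1)}] The total excess is at most $K/50$, and every cluster has at most $\sqrt K$ edges.
\item[\textbf{(R2)}] A run of non-flat blocks has width at most $3\ell$, because its width is at most twice its excess.
\item[\textbf{(R3)}] Between two consecutive common cuts of $\hat\alpha$ and $\alpha'$, the total excess $e$ is at most $1.13\ell$, because there are at most $e+1$ lines between them.
\end{itemize}

Unroll $\hat\alpha$ into an infinite word in the plane, invariant under translation by $(K,-1)$. Suppose that line $m$ carries a flat block. Take the part on the lines $m-K+1,\dots,m$, and replace that flat block by an upward kink, called the \emph{marker}. The result closes up into an animal $\alpha_m$ on the cylinder, of weight $\bar\ep\,w(\hat\alpha)$. Passing to the next flat line moves the marker there and lowers the part in between by one. Also, $\alpha_{m+K}$ is $\alpha_m$ lowered by one.

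Lift $\alpha'$ to the cylinder. Call $m$ \emph{admissible} if, on every line, all vertices of $\alpha_m$ lie strictly above those of $\alpha'$ and strictly below those of $\alpha'+(0,L)$. Vertices of clusters are included. By monotonicity and (R1), the admissible values form a non-empty sequence $m_0<\dots<m_R$ of consecutive flat lines, with $R\le KL$.

The contours of $\alpha_{m_k}$ and $\alpha'$ form a skeleton $\xi_k$ on the torus. It has a layer of spin $b$ below $\alpha_{m_k}$ and a layer of spin $a$ above it.

The two animals and the position $z$ of the marker determine the route and $k$. Since the animals are vertex-disjoint, the weight of the route is a term of the sum \eqref{e_animal} for $\xi_k$. All terms in that sum are non-negative. Therefore, for every $z$ and $\xi$,
\begin{equation}\label{e_subm}
\sum\big\{\text{weight}:(\text{route},k)\text{ with $\xi_k=\xi$ and marker at $z$}\big\}\le(1+o(1))W(\xi).
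\end{equation}
If we add small contours with law $\pi_{V(\xi)}$, then by \eqref{e_W} we obtain measures $\rho_z\le(q+o(1))\mu$. We apply Lemma \ref{l_move} to restrictions of these measures.

Let $\sum^w$ denote the weighted sum over routes. By telescoping,
\begin{equation}\label{e_tele}
\mm|\bar f_a-\bar f_b|\le\sum\nolimits^w\Big[|\bar f_b-F(\xi_0)|+\sum_{k<R}|F(\xi_k)-F(\xi_{k+1})|+|F(\xi_R)-\bar f_a|\Big].
\end{equation}

\subsection{Bulk part}

The \emph{type} of the step $\xi_k\to\xi_{k+1}$ is the word $P$ of non-flat blocks between the lines $m_k$ and $m_{k+1}$. There are at most $C^e$ types of excess $e\ge1$. Let $\mm_P$ be the total weight of the steps of type $P$. Each route makes at most $L$ turns. So Lemma \ref{l_word}, \eqref{e_z} and \eqref{e_mass} give
\begin{equation}\label{e_mP}
\mm_\emptyset\le KL\mm,\qquad\mm_P\le o(1)\,C^e\ep^{e-1}KL\mm\quad\text{if }e=e(P)\ge1.
\end{equation}
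A step of empty type is a single flip that preserves the energy. Let $D'(f)$ be the part of $D(f)$ coming from the pairs whose skeletons form such a step and whose small contours coincide.

\begin{lem}\label{l_cross}
A step of type $P$ with excess $e\ge1$ can be performed by at most $Ce$ flips, with energy at most $H(\xi_k)+\lfloor e/2\rfloor$. The flips depend only on $P$ and, by translation, on $z$.
\end{lem}

\begin{proof}
Let $g(x,y)$ be the spin configuration in the plane defined by the unrolled word. Treat the columns between the two marker positions from left to right. In column $x$, replace $g(x,y)$ by $g(x,y+1)$ in increasing order of $y$. This takes one flip for each horizontal edge of the contour.

Suppose that column $x$ has been treated up to height $y_0$. The number $j$ of disagreements inside that column is unchanged. For $y\le y_0$, we compare $g(x,y+1)$ with $g(x+1,y)$ on the right. For $y>y_0$, we compare $g(x,y)$ with $g(x-1,y+1)$ on the left. All other comparisons are translates of the original ones. By the triangle inequality, the energy exceeds that of the word without a marker by at most $j$. The marker itself costs $1$, and $j-1\le\lfloor e/2\rfloor$ by Lemma \ref{l_block}-(2). By subadditivity, the second interface does not increase this bound.
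\end{proof}

\begin{lem}\label{l_bulk}
We have
\[
\sum\nolimits^w\sum_{k<R}|F(\xi_k)-F(\xi_{k+1})|\le(KL\mm)^{1/2}\big[(qD'(f))^{1/2}+o(1)D(f)^{1/2}\big].
\]
\end{lem}

\begin{proof}
Consider a step $\xi\to\xi'$ of type $P$ and excess $e$. Put $A=V(\xi)\cup V(\xi')$ and $g_\xi(\omega)=f(\xi+\phi_\omega)$. Then
\begin{equation}\label{e_three}
|F(\xi)-F(\xi')|\le\pi_A(|g_\xi-g_{\xi'}|)+|\pi_{V(\xi)}(g_\xi)-\pi_A(g_\xi)|+|\pi_{V(\xi')}(g_{\xi'})-\pi_A(g_{\xi'})|.
\end{equation}
The set $A\setminus V(\xi)$ has at most $C(e+1)$ vertices, and its position relative to $z$ depends only on $P$. By \eqref{e_dom}, every set $A'$ with $V(\xi)\subseteq A'\subseteq A$ satisfies
\[
\pi_{A'}\le(1+C\ep^4)^{C(e+1)}\pi_{V(\xi)}.
\]

\emph{First term, $P=\emptyset$.} Each pair in $D'$ determines $z$ and the direction of the step. By \eqref{e_subm}, it receives weight at most $q+o(1)$ times its conductance. The Cauchy--Schwarz inequality bounds the total by $[(q+o(1))KL\mm D'(f)]^{1/2}$.

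\emph{First term, $P\ne\emptyset$.} By Lemmas \ref{l_move} and \ref{l_cross}, \eqref{e_sub} and \eqref{e_mP}, the total is at most
\[
\sum_{P\ne\emptyset}C^e\big[\ep^{-\lfloor e/2\rfloor}\mm_PD(f)\big]^{1/2}\le o(1)[KL\mm D(f)]^{1/2}\sum_{e\ge1}C^e\ep^{(\lceil e/2\rceil-1)/2}.
\]
The last sum is bounded.

\emph{Second term.} Add the vertices $v$ of $A\setminus V(\xi)$ one at a time, and apply Lemma \ref{l_screen}. Fix $P$, and fix $v$ and a small contour $\eta$ relative to $z$. The restriction of our measures to the steps of type $P$ and to the event $\eta\in\omega$ has mass at most $\ep^{|\eta|}\mm_P$. By (E), erasing $\eta$ takes at most $|\eta|^2$ flips with $\Delta=0$. Lemma \ref{l_move} bounds the total by
\[
\sum_PC^{e+1}\max_v\sum_\eta e^{-d(v,\eta)}|\eta|^2\big[\ep^{|\eta|}\mm_PD(f)\big]^{1/2}\le C\ep^2[KL\mm D(f)]^{1/2}.
\]
The third term in \eqref{e_three} is treated in the same way, using the marker of $\xi'$.
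\end{proof}

\subsection{Edge part}

\begin{lem}\label{l_edge}
We have $\sum^w|F(\xi_R)-\bar f_a|\le CK^{0.6}[\mm D(f)]^{1/2}$. The same bound holds for $\sum^w|F(\xi_0)-\bar f_b|$.
\end{lem}

\begin{proof}
Rotation by $\pi$, together with an exchange of $a$ and $b$, reverses the routes. So it suffices to prove the first bound. Write $\xi=\xi_R$ and $m=m_R$.

\emph{A narrow column.} The next flat line $m'$ is not admissible. Hence, on some line $i\in(m,m']$, the lowest vertex of $\alpha_m$ is exactly one unit above the highest vertex of $\alpha'$. Take the common cuts immediately to the left and right of $i$, and let $e$ be the total excess of $\hat\alpha$ and $\alpha'$ between them.

Apply Lemma \ref{l_block}-(3) to $\hat\alpha$ and to $\alpha'$ on this arc, with $\hat\alpha$ placed so as to agree with $\alpha_m$ on line $i$. The vertical gaps between the two words in the two cuts sum to at most $e+2$. On this arc, $\alpha_m$ lies at or below $\hat\alpha$. So in one of the two cuts, the layer of spin $b$ in $\xi$ consists of $j\le1+\lfloor e/2\rfloor$ sites. Call this column $0$. By (R2) and (R3), it is within distance $C\ell$ of the marker.

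Put $\Delta=2(j-1)$. If $\ell=1$, then (R3) gives $e\le1$ and $\Delta=0$. Otherwise $\Delta\le1.13\beta^{-1}\log K$. In both cases,
\begin{equation}\label{e_Delta}
e^{\beta\Delta}\le K^{1.13}.
\end{equation}

\emph{Erasing the layer.} Lift the layer to the cylinder, with spin $a$ outside it. Set its sites to $a$ in the columns $0,1,\dots,K-1$, going rightwards, and from top to bottom in each column. Projecting to the torus gives a path from $\xi$ to $\mathbf a$. Projection does not increase the energy, and it preserves the initial energy.

In column $0$, the energy rises by at most $\Delta$. From then on, it does not increase, by (E). Completing a further column removes its horizontal edges, of which there are at least two. It does not increase the number of vertical edges, since that column now copies its left neighbor. Thus, while column $n$ is being erased, the energy is at most
\[
H(\xi)+\Delta-2(n-1)_+ .
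\]

The modifications made up to column $n$, viewed from the marker, are determined by $j$, by the position of column $0$, and by the blocks of the two words that meet an arc of at most $n+C\ell$ lines. By regularity, there are at most $C^{n+\ell}$ possibilities for these data, and column $n$ requires at most $C(n+\ell)$ flips. Each possibility has mass at most $\mm$. Hence Lemma \ref{l_move}, \eqref{e_sub} and \eqref{e_Delta} give
\begin{align*}
\sum\nolimits^w\pi_{V(\xi)}(|g_\xi-g_{\mathbf a}|)&\le\sum_{n\ge0}C^{n+\ell}\ep^{(n-1)_+}\big[K^{1.13}\mm D(f)\big]^{1/2}\\
&\le CK^{0.6}[\mm D(f)]^{1/2}.
\end{align*}
In the last step we used $C^\ell\le CK^{o(1)}$.

\emph{Relaxation in the phase.} By \eqref{e_dom}, we have $\pi_{V(\xi)}\le C^K\pi_\emptyset$. Proposition \ref{p_P}-(2) then gives $|\pi_{V(\xi)}(g_{\mathbf a})-\bar f_a|\le[C^KD(f)]^{1/2}$. Since $C^K\mm\to0$, the weighted sum of these terms is $o(1)[\mm D(f)]^{1/2}$.
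\end{proof}

\begin{proof}[Proof of Proposition \ref{p_low}]
Insert Lemmas \ref{l_bulk} and \ref{l_edge} into \eqref{e_tele}, and note that $K^{0.6}=o(\sqrt{KL})$. By \eqref{e_z} and \eqref{e_mass},
\begin{equation}\label{e_class}
\frac{\nu_0}{4qT}(\bar f_a-\bar f_b)^2\le D'(f)+o(1)D(f).
\end{equation}
We may repeat the construction after exchanging $a$ and $b$, after reflecting in a vertical axis, and, when $K=L$, after transposing the lattice. This gives $4/\nu_0$ versions of \eqref{e_class} for each set $\{a,b\}$.

The sets of pairs that define the corresponding forms $D'$ are disjoint. Indeed, a pair determines the direction in which the moving interface winds, the skeleton spins on its two sides, and the sign of the marker. Summing \eqref{e_class} over all versions and all $\{a,b\}$ gives $Q(\bar f)\le(1+o(1))D(f)$.
\end{proof}

\end{document}
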